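\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[comma,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asmp}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\1}{\mathbbm{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CW}{\mathcal{CW}}
\newcommand{\Tc}{\mathcal{T}_{\mathfrak{c}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathop{}\!\mathrm{d}}

\title{Sharp rates and stability of causal optimal transport\\ without time shifts}
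\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how closely one random walk can follow another without looking into the future.
Suppose that the two step distributions have finite moments of all orders, which agree exactly up to order \(p\geq2\).
Then the smallest uniform error of a causal coupling over \(n\) steps is \(n^{\gamma+o(1)}\) with \(\gamma=1/(2+(p-1)2^{p+1})\).
This holds in every dimension, almost surely and in \(L^q\) for \(q\leq p-1\).
For \(q\geq p\) the exponent becomes \(1/(2+(p-1)2^{p})\).
Hence the logarithmic Koml\'os--Major--Tusn\'ady rate is out of reach of causal couplings, while Skorokhod's exponent \(1/4\) is never optimal.
We deduce the exact exponent of convergence in causal Wasserstein distance for Donsker's theorem and for scalar Wong--Zakai schemes.
For the simple random walk, the quadratic causal distance to Brownian motion is \(n^{-8/17+o(1)}\).
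We also prove that causal transport values are continuous in the adapted weak topology, with no time shift, when one limiting filtration is immersed in that of a L\'evy process, and that this fails for some continuous martingale.
\end{abstract}

\begin{description}
\item[Mathematics Subject Classification (2020):] 60F17, 60F15, 49Q22, 60G50
\item[Keywords:] causal optimal transport, strong approximation, Donsker's theorem, convergence rate, stability.
\end{description}

\section{Introduction}

Donsker's theorem becomes quantitative once the random walk and its limit are placed on one probability space.
Consider two random walks and their uniform distance,
\begin{equation}
\label{eqn-walks}
S_k=\xi_1+\dots+\xi_k,\qquad \bar S_k=\eta_1+\dots+\eta_k,\qquad \Delta_n=\max_{k\leq n}|S_k-\bar S_k|,
\end{equation}
where the steps are centered with identity covariance.
When one of the walks is Gaussian, Skorokhod's embedding gives \(\Delta_n=n^{1/4+o(1)}\) in dimension one.
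Under exponential moments, the coupling of \citet{kmt} gives the optimal order \(\log n\).
In both constructions, the first \(k\) steps of one walk use information about the other from after time \(k\).

Causal optimal transport forbids this.
A coupling is \emph{causal} if the target is produced from the past of the source and from independent randomness.
For filtered processes \((X,\bF)\) and \((Y,\bG)\), the causal transport problem and the causal Wasserstein distance are
\begin{equation}
\label{eqn-transport}
\Tc(X,Y;c)=\inf_{\pi\in\Pi_{\mathfrak c}(\bF,\bG)}E_\pi[c(X,Y)],\qquad
\CW_q(X,Y)=\inf_{\pi\in\Pi_{\mathfrak c}(\bF,\bG)}E_\pi[\|X-Y\|_\infty^q]^{1/q}.
\end{equation}
Recently, \citet{jl} proved that causal and bicausal transport values are stable when all filtrations are moved forward by a common vanishing time shift.
They applied this to discretizations built from the increments of the limiting Brownian motion.
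In this paper we keep the causality constraint exact and allow general steps.
We ask at what rate the discrete problems converge, and whether causal transport needs time shifts at all.

Our main contribution is a causal counterpart of the Koml\'os--Major--Tusn\'ady theorem.
Suppose that the step distributions have finite moments of all orders, which agree up to order \(p\geq2\) but not at order \(p+1\).
Set
\begin{equation}
\label{eqn-gamma}
\gamma_0=\frac{1}{2+(p-1)2^{p+1}},\qquad \gamma_1=\frac{1}{2+(p-1)2^{p}}.
\end{equation}
Theorem~\ref{thm-main} states that, in every dimension,
\begin{equation}
\label{eqn-intro-main}
\inf_{\pi\text{ causal}}E_\pi[\Delta_n^q]^{1/q}=
\begin{cases}
n^{\gamma_0+o(1)},&0<q\leq p-1,\\
n^{\gamma_1+o(1)},&q\geq p,
\end{cases}
\end{equation}
and that \(\gamma_0\) is also the optimal almost sure exponent.
Every positive integer \(q\) is covered.
For a skewed walk against a Gaussian one, the exponents are \(1/10\) and \(1/6\).
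For the simple random walk against a Gaussian one, they are \(1/34\) and \(1/18\).

Here is the heuristic behind \eqref{eqn-gamma}.
Suppose that \(S-\bar S\) stays of size \(D\), and measure space in units of \(D\) and time in units of \(D^2\).
Consider the moments of \(S_k-\bar S_k\) conditionally on the past of the target.
Causality ties the drift of each moment to the volatility of the preceding one.
The mismatch at order \(p+1\) forces the \(p\)-th moment to have volatility \(D^{1-p}\).
To keep a process of volatility \(\sigma\) bounded, one needs a drift of order \(\sigma^2\).
Thus the volatility is squared each time we go down by one order.
The cascade ends at the conditional mean or, if rare large errors are tolerated, at the conditional probability that no such error has occurred.
The last volatility must be at most \(D/\sqrt n\), and this gives \(D=n^{\gamma_1}\) and \(D=n^{\gamma_0}\), respectively.
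We turn this cascade into an explicit coupling and into a matching lower bound.

Our second contribution transfers \eqref{eqn-intro-main} to continuous time.
Let \(W^n\) be the rescaled polygonal random walk and \(B\) a Brownian motion.
Theorem~\ref{thm-donsker} gives the exact exponent of \(\CW_q(W^n,B)\) and \(\CW_q(B,W^n)\).
For the simple random walk, both are
\[
n^{-8/17+o(1)}\quad\text{for }1\leq q\leq 2,\qquad n^{-4/9+o(1)}\quad\text{for }q\geq3.
\]
The same exponents govern Wong--Zakai schemes for non-degenerate scalar equations, and the one for \(q=1\) bounds the error in the associated transport values.

Our third contribution concerns general filtered processes.
Theorem~\ref{thm-stab} shows that
\begin{equation}
\label{eqn-intro-stab}
\Tc(X^n,Y^n;c_n)\longrightarrow\Tc(X,Y;c)
\end{equation}
under adapted weak convergence of the marginals, with the original filtrations on both sides.
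We need one limiting filtration to be \emph{delayable}, which holds for every filtration immersed in that of a L\'evy process.
Such a condition cannot be avoided: \eqref{eqn-intro-stab} fails for a continuous martingale with volatility in \([1,2]\) and its natural filtration.

\subsection{Related literature}

The causal transport problem goes back to \citet{lassalle}; see \citet{bblz} and \citet{abz} for its development in discrete and continuous time.
Stability in discrete time is due to \citet{ep}.
In continuous time, the closest works are \citet{jl} and \citet{bbpsz}.
The latter metrizes the adapted weak topology by allowing a small anticipation, and proves quantitative Donsker theorems for this relaxed distance.
Quantization in the same distance is studied by \citet{hy}.
Under exact bicausality, a random walk and a Brownian motion can only be coupled independently.
In contrast, \citet[Remark C.3]{bbpsz} observe that the exact causal distance tends to zero, by delaying the Brownian motion.
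Theorem~\ref{thm-donsker} finds the rate of that convergence.
The positive results of Section~\ref{sec-stab} combine their delay idea with the gluing and compactness argument of \citet{jl}.

For the rate of Skorokhod's embedding we refer to \citet{kiefer}, and for the multidimensional logarithmic rate to \citet{zaitsev}.
We are not aware of an earlier polynomial lower bound for causal couplings of walks with all moments, or of a causal coupling with the exponents \eqref{eqn-gamma}.

The conditional law of the source given the target is used as a state variable by \citet{bbez}, who reduce causal transport from a finite-state chain to a diffusion to a constrained control problem for this filter.
We take the same viewpoint, and Lemma~\ref{lem-filter} is an approximate discrete-time version of the passage from filters to couplings.
Our counterexample is inspired by the time-changed Brownian filtration of \citet{es}, where earlier randomness decides when later information arrives.

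\subsection{Outline}

Section~\ref{sec-prelim} collects the definitions.
Section~\ref{sec-upper} states the main theorem and constructs the couplings.
Section~\ref{sec-lower} proves the lower bounds.
Section~\ref{sec-disc} treats Donsker's theorem and Wong--Zakai schemes, and Section~\ref{sec-stab} treats stability.

\section{Preliminaries}
\label{sec-prelim}

\subsection{Notations}

We write \(\|\cdot\|_m\) for the \(L^m\) norm of a random variable, and \(\|\cdot\|_{L^1}\) for the integral norm of a function of the space variable.
Positive and negative parts are \(x^+\) and \(x^-\), and multi-indices have their usual meaning.
Constants \(C\) may change from line to line and never depend on \(n\) or on the coupling.

For a polynomial \(A(\theta)=\sum_\beta A_\beta\theta^\beta\) on \(\R^d\) and \(r\geq1\), we set
\[
|A|_r=\sum_\beta|A_\beta|r^{-|\beta|},\qquad |A|=|A|_1.
\]
For a random polynomial, \(\|A\|_m\) is the \(L^m\) norm of \(|A|\).

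We use the following consequence of the inequality of \citet{burkholder}.
If \((d_i)\) are martingale differences in a fixed finite-dimensional normed space and \(m\geq2\), then
\begin{equation}
\label{eqn-burk}
\Bigl\|\max_{k}\Bigl|\sum_{i\leq k}d_i\Bigr|\Bigr\|_m\leq C_m\Bigl(\sum_i\|d_i\|_m^2\Bigr)^{1/2}.
\end{equation}

\subsection{Causal couplings with a lag}

A filtered process \((X,\bF)\) is an adapted process indexed by \([0,1]\), with paths in a Polish space.
It is defined on a standard Borel probability space whose \(\sigma\)-algebra is \(\F_1\) up to null sets; this can always be arranged by passing to a factor.
Unless stated otherwise, processes carry their raw natural filtrations.
We let \(\F_t\) be trivial for \(t<0\) and equal to \(\F_1\) for \(t>1\).

\begin{defn}
For \(a\in\R\), let \(\Pi_a(\bF,\bG)\) be the set of couplings \(\pi\) of the two probability spaces such that \(E_\pi[\psi|\F_1]\) has an \(\F_{t+a}\)-measurable version for all \(t\in\R\) and all bounded \(\G_t\)-measurable \(\psi\).
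The causal couplings are \(\Pi_{\mathfrak c}=\Pi_0\).
\end{defn}

A positive \(a\) allows anticipation, and a negative \(a\) imposes a delay.

\begin{lem}[Gluing]
\label{lem-glue}
Glue \(\pi\in\Pi_a(\bF,\bG)\) and \(\pi'\in\Pi_{a'}(\bG,\mathbf H)\) conditionally independently over the middle space.
Then the outer marginal belongs to \(\Pi_{a+a'}(\bF,\mathbf H)\).
\end{lem}
\begin{proof}
For bounded \(\mathcal H_t\)-measurable \(\psi\) we have \(E[\psi|\F_1]=E[E[\psi|\G_1]|\F_1]\), and \(E[\psi|\G_1]\) is \(\G_{t+a'}\)-measurable.
\end{proof}

\subsection{Random walks}

Let \(S\) and \(\bar S\) be as in \eqref{eqn-walks}, with i.i.d.\ steps \(\xi_k\sim\mu\) and i.i.d.\ steps \(\eta_k\sim\nu\) in \(\R^d\).
A coupling is causal from \(S\) to \(\bar S\) if, for every \(k\),
\begin{equation}
\label{eqn-causal}
(\xi_j)_{j>k}\text{ is independent of }(\xi_j,\eta_j)_{j\leq k}.
\end{equation}
Since the \(\xi_j\) are independent, this is the usual conditional independence condition.
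We write \(\G_k=\sigma(\eta_1,\dots,\eta_k)\), and denote the moments by \(\mu_\beta=E[\xi_1^\beta]\) and \(\nu_\beta=E[\eta_1^\beta]\).

\begin{asmp}
\label{asmp}
The laws \(\mu,\nu\) are centered, with identity covariance and finite moments of all orders.
For an integer \(p\geq2\):
\begin{enumerate}[(i)]
\item \(\mu_\beta=\nu_\beta\) whenever \(|\beta|\leq p\);
\item \(\mu_\beta\neq\nu_\beta\) for some \(\beta\) with \(|\beta|=p+1\).
\end{enumerate}
\end{asmp}

By \eqref{eqn-burk} and the finiteness of all moments, every coupling satisfies
\begin{equation}
\label{eqn-crude}
\|\Delta_n\|_m\leq C_m\sqrt n,\qquad \Bigl\|\max_{k\leq n}(|\xi_k|+|\eta_k|)\Bigr\|_m\leq C_{m,\eps}n^\eps\qquad(m\geq1,\ \eps>0).
\end{equation}

\section{Causal strong approximation}
\label{sec-upper}

\begin{thm}[Causal strong approximation]
\label{thm-main}
Let Assumption~\ref{asmp} hold, and let \(\gamma_0,\gamma_1\) be given by \eqref{eqn-gamma}.
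\begin{enumerate}[(i)]
\item Let either \(0<q\leq p-1\) and \(\gamma=\gamma_0\), or \(p\leq q<\infty\) and \(\gamma=\gamma_1\).
There is \(c>0\) such that, for every \(\eps>0\) and all sufficiently large \(n\),
\[
c\,n^{\gamma}\leq\inf_{\pi\text{ causal}}E_\pi[\Delta_n^q]^{1/q}\leq n^{\gamma+\eps}.
\]
\item Under every causal coupling of the infinite walks,
\[
\liminf_{n\to\infty}\frac{\log\Delta_n}{\log n}\geq\gamma_0\quad\text{almost surely}.
\]
There is a causal coupling under which \(\log\Delta_n/\log n\to\gamma_0\) almost surely.
\end{enumerate}
The upper bounds do not require Assumption~\ref{asmp}(ii).
\end{thm}

This section proves the upper bounds.
We first write down a candidate for the conditional density of the source given the target, and then produce a coupling that realizes it.

\subsection{From filters to couplings}

Let \(\mathcal Z=\{1,\dots,L\}\times\R^d\) carry the product of counting and Lebesgue measure.
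Convolution with \(\mu\) acts on the second variable.
In the next lemma, \(F_k\) is an approximate conditional density of \((\ell,U+S_k)\) given \(\G_k\), where the label \(\ell\) and the offset \(U\) are drawn at time zero.
Its hypotheses involve only the law of the target.

\begin{lem}
\label{lem-filter}
For \(0\leq k\leq n\), let \(F_k=F_k(\eta_1,\dots,\eta_k;\cdot)\) be a jointly measurable real function on \(\mathcal Z\) with \(E\|F_k\|_{L^1}<\infty\).
Assume that \(F_0\geq0\), that \(\int F_0\leq1\), and that each of
\begin{equation}
\label{eqn-errors}
E\|F_k^-\|_{L^1},\qquad E\Bigl(\int F_k-1\Bigr)^+,\qquad E\bigl\|E[F_{k}|\G_{k-1}]-F_{k-1}*\mu\bigr\|_{L^1}
\end{equation}
is at most \(e\) for \(1\leq k\leq n\).
Then there is a causal coupling from \(S\) to \(\bar S\) which carries a \(\mathcal Z\)-valued random variable \((\ell,U)\) and an event \(\Gamma\) such that
\[
P(\Gamma^c)\leq1-\int F_0+7ne,\qquad P(\Gamma,\ \ell=l)\leq\int_{\R^d}F_0(l,x)\md x,
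\]
and, almost surely on \(\Gamma\), \(F_k(\ell,U+S_k)>0\) for all \(0\leq k\leq n\).
\end{lem}

\begin{proof}
Set \(f_k=F_k^+/\max\{1,\|F_k^+\|_{L^1}\}\).
Then \(f_0=F_0\), \(\int f_k\leq1\), and
\[
\|f_k-F_k\|_{L^1}\leq2\|F_k^-\|_{L^1}+\Bigl(\int F_k-1\Bigr)^+.
\]
For \(y\in(\R^d)^k\), write \(\bar f_{k+1}(y;\cdot)=\int f_{k+1}(y,y';\cdot)\nu(\md y')\).
It follows that
\begin{equation}
\label{eqn-seven}
E\|\bar f_{k+1}-f_k*\mu\|_{L^1}\leq7e.
\end{equation}
Put \(h_k=\max\{\bar f_{k+1},f_k*\mu\}\), and use the convention \(0/0=0\).

We construct the coupling step by step, together with a status, alive or dead.
We maintain two properties: \(\eta_{1:k}=(\eta_1,\dots,\eta_k)\) has law \(\nu^{\otimes k}\), and
\begin{equation}
\label{eqn-alive}
P\bigl(\text{alive at }k,\ \eta_{1:k}\in\md y,\ (\ell,U+S_k)\in\md z\bigr)=g_k(y;z)\,\nu^{\otimes k}(\md y)\md z\quad\text{with }g_k\leq f_k.
\end{equation}
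At time zero we draw the status and \((\ell,U)\) so that \(g_0=f_0\).

Suppose the construction has reached time \(k\).
Draw \(\xi_{k+1}\) independently of the past, and let \(y=\eta_{1:k}\) and \(z=(\ell,U+S_{k+1})\).
If the system is alive, it survives and chooses \(\eta_{k+1}\) according to the sub-probability measure
\[
\frac{f_{k+1}(y,y';z)}{h_k(y;z)}\,\nu(\md y'),
\]
and it dies with the remaining probability.
Then \eqref{eqn-alive} holds at time \(k+1\) with
\[
g_{k+1}=\frac{g_k*\mu}{h_k}\,f_{k+1}\leq f_{k+1}.
\]
By \eqref{eqn-seven}, the probability of dying at this step is
\[
E\int(g_k*\mu)\Bigl(1-\frac{\bar f_{k+1}}{h_k}\Bigr)\leq E\int(h_k-\bar f_{k+1})\leq7e.
\]

It remains to choose \(\eta_{k+1}\) when the system has died, now or earlier.
Let \(m(y,y')=\int g_{k+1}(y,y';z)\md z\), which is at most \(1\).
Given \(\eta_{1:k}=y\), the system is dead at time \(k+1\) with probability \(\int(1-m(y,y'))\nu(\md y')\).
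On that event we draw \(\eta_{k+1}\) from the probability measure proportional to \((1-m(y,y'))\nu(\md y')\).
The alive and dead contributions add up to \(\nu(\md y')\), so \(\eta_{1:k+1}\) has law \(\nu^{\otimes(k+1)}\).

Each \(\xi_{k+1}\) is independent of everything drawn before it, which gives \eqref{eqn-causal}.
We take for \(\Gamma\) the event of being alive at time \(n\).
The remaining claims follow from \eqref{eqn-alive}.
\end{proof}

\subsection{Polynomial filters}

Let \(\varphi\) be the probability density proportional to \(\exp(-1/(1-|x|^2))\1_{\{|x|<1\}}\), and let \(\varphi_r=r^{-d}\varphi(\cdot/r)\).
To a polynomial \(A\) we associate the function
\[
A[r]=A(-\nabla)\varphi_r.
\]
It vanishes outside the ball of radius \(r\), and its integral is \(A(0)\).

Fix an integer \(J\geq p+1\).
For polynomials of degree at most \(2J\) we have
\begin{equation}
\label{eqn-bump}
\|A[r]\|_{L^1}\leq C|A|_r,\qquad \|A[r]^-\|_{L^1}\leq C|A-1|_r^J.
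\end{equation}
The first bound is immediate.
For the second, let \(g=\max_{|\beta|\leq2J}|\partial^\beta\varphi|/\varphi\) on the unit ball.
It grows at most like a power of \(1/(1-|x|^2)\), so \(\int g^J\varphi<\infty\).
Now use \(A[r]\geq\varphi_r\,(1-|A-1|_r\,g(\cdot/r))\) and the inequality \((1-s)^-\leq s^J\) for \(s\geq0\).

Under the map \(A\mapsto A[r]\), convolution with \(\mu\) corresponds formally to multiplication by the formal series \(M_\mu(\theta)=\sum_\beta\mu_\beta\theta^\beta/\beta!\).
We define \(M_\nu\) in the same way, and write \(\equiv\) for equality of all terms of degree at most \(J\).

\begin{lem}
\label{lem-div}
There is a linear map \(Q\), from formal series \(N\) without constant term to \(\R^d\)-valued polynomials of degree less than \(J\), such that \(QN\cdot\nabla M_\nu\equiv N\).
The part of \(QN\) of degree \(j\) depends only on the parts of \(N\) of degree at most \(j+1\).
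\end{lem}
\begin{proof}
We have \(\nabla M_\nu(\theta)=\theta+{}\)terms of higher degree.
Define the homogeneous parts \(v_0,\dots,v_{J-1}\) of \(QN\) recursively.
Let \(H\) be the part of degree \(j+1\) of \(N-(v_0+\dots+v_{j-1})\cdot\nabla M_\nu\), and set \(v_j=\nabla H/(j+1)\).
Euler's identity gives \(v_j\cdot\theta=H\), as required.
\end{proof}

The next proposition realizes the cascade described in the introduction.
The index \(\iota\) is the order at which the cascade stops.

\begin{prop}
\label{prop-poly}
Fix \(\iota\in\{0,1\}\) and \(\eps>0\), and set \(\kappa=n^\eps\) and \(D=\kappa^2n^{\gamma_\iota}\).
Let \(R\geq D\) and \(\delta=(D/R)^{p-1}\).
There are \((\G_k)\)-adapted random polynomials \(A_0=1,A_1,\dots,A_n\) of degree less than \(J\) such that, for \(n\geq n_0\), \(r\geq\kappa R\) and all \(k\),
\begin{gather}
\bigl\|\,|A_k-1|_r\bigr\|_J\leq C\delta/\kappa,\label{eqn-small}\\
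E\bigl\|E\bigl[A_{k+1}[r](\cdot-\eta_{k+1})\big|\G_k\bigr]-A_k[r]*\mu\bigr\|_{L^1}\leq C\kappa^{-J}.\label{eqn-residual}
\end{gather}
If \(\iota=1\), then also \(A_k(0)=1\).
The constants \(C\) and \(n_0\) depend only on \(\mu,\nu,p,J,\eps\).
\end{prop}

\begin{proof}
\emph{Step 1.} We choose the scales. For \(j\geq0\) set
\[
\sigma_j=\kappa^{-2}\,n^{-\gamma_\iota(p-1)2^{(p-j)^+}},\qquad \alpha_j=\delta R^j,\qquad w_j=\delta R^{j-1}\sigma_j.
\]
The part of \(A_k-1\) of degree \(j\) will have size at most \(\alpha_j\) and volatility of order at most \(w_j\).
It will be damped at the rate
\[
\lambda_j=0\quad\text{for }j\leq\iota,\qquad \lambda_j=\kappa^2\sigma_j^2/R^2\in(0,1]\quad\text{for }j>\iota.
\]
The sequences \((\sigma_j)\) and \((w_j)\) are non-decreasing.
We have \(\sigma_j\geq D^{1-p}\) for \(j\geq p\), and \(\kappa^2\sigma_j^2\leq\sigma_{j-1}\) for \(j\geq1\).
Therefore
\begin{equation}
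\label{eqn-scale1}
1\leq w_p,\qquad \alpha_j\leq w_{j+p},\qquad \lambda_{j+1}\alpha_{j+1}\leq w_{j}\qquad(j\geq0).
\end{equation}
We also have
\begin{equation}
\label{eqn-scale2}
\min\{n,1/\lambda_j\}^{1/2}\,w_j\leq\alpha_j/\kappa\qquad(j\geq\iota).
\end{equation}
For \(j>\iota\), this follows from the definition of \(\lambda_j\).
For \(j=\iota\), the definition \eqref{eqn-gamma} gives
\[
\frac{\sqrt n\,w_\iota}{\alpha_\iota}=\frac{\sqrt n\,\sigma_\iota}{R}\leq\kappa^{-2}\,n^{1/2-\gamma_\iota(1+(p-1)2^{p-\iota})}=\kappa^{-2}.
\]

\emph{Step 2.} We define the polynomials.
Let \(\Lambda\) multiply the homogeneous part of degree \(j\) by \(\lambda_j\), and set
\begin{equation}
\label{eqn-recursion}
V_k=Q\bigl(A_k(M_\mu-M_\nu)+(\Lambda A_k)M_\nu\bigr),\qquad A_{k+1}=A_k-\Lambda A_k+\eta_{k+1}\cdot V_k.
\end{equation}
The argument of \(Q\) has no constant term because \(\lambda_0=0\).
By Lemma~\ref{lem-div},
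\begin{equation}
\label{eqn-formal}
(A_k-\Lambda A_k)M_\nu+V_k\cdot\nabla M_\nu-A_kM_\mu\equiv0.
\end{equation}

\emph{Step 3.} We prove \eqref{eqn-small}.
Let \(a_j(k)\) and \(v_j(k)\) be the parts of degree \(j\) of \(A_k-1\) and \(V_k\).
By Assumption~\ref{asmp}(i), the series \(M_\mu-M_\nu\) has no terms of degree at most \(p\).
Hence Lemma~\ref{lem-div} gives
\begin{equation}
\label{eqn-vol}
|v_j(k)|\leq C\Bigl(\1_{\{j\geq p\}}+\sum_{0\leq i\leq j-p}|a_i(k)|+\sum_{1\leq i\leq j+1}\lambda_i|a_i(k)|\Bigr).
\end{equation}
If \(\iota=1\), the right-hand side vanishes for \(j=0\).
In that case \(a_0(k)=0\) for all \(k\), that is, \(A_k(0)=1\).

We show by induction on \(k\) that \(\|a_j(k)\|_J\leq\alpha_j\) for all \(j\).
This is clear for \(k=0\).
If it holds up to time \(k<n\), then \eqref{eqn-scale1} and \eqref{eqn-vol} give \(\|v_j(s)\|_J\leq Cw_j\) for \(s\leq k\).
By \eqref{eqn-recursion},
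\[
a_j(k+1)=\sum_{s=0}^k(1-\lambda_j)^{k-s}\,\eta_{s+1}\cdot v_j(s).
\]
The summands are martingale differences, and \(\eta_{s+1}\) is independent of \(v_j(s)\).
For \(j\geq\iota\), we obtain from \eqref{eqn-burk} and \eqref{eqn-scale2}
\begin{equation}
\label{eqn-closing}
\|a_j(k+1)\|_J\leq C\min\{n,1/\lambda_j\}^{1/2}\,w_j\leq C\alpha_j/\kappa,
\end{equation}
with \(C\) independent of \(k\), \(n\) and \(R\).
This closes the induction as soon as \(\kappa\geq C\).
Dividing \eqref{eqn-closing} by \(r^j\) and summing over \(j<J\) yields \eqref{eqn-small}.

\emph{Step 4.} We prove \eqref{eqn-residual}.
For \(A\) of degree less than \(J\) and \(y\in\R^d\), Taylor's formula and \eqref{eqn-bump} give
\[
\Bigl\|A[r](\cdot-y)-\Bigl(A\sum_{|\beta|\leq J}\frac{y^\beta\theta^\beta}{\beta!}\Bigr)[r]\Bigr\|_{L^1}\leq C|y|^{J+1}r^{-J-1}|A|.
\]
Apply this to \((A_{k+1},\eta_{k+1})\) and take the conditional expectation given \(\G_k\).
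Apply it also to \((A_k,y)\) and integrate with respect to \(\mu(\md y)\).
Up to an error of norm at most \(Cr^{-J-1}(|A_k|+|V_k|)\), the function in \eqref{eqn-residual} is then \(H[r]\), where \(H\) is the left-hand side of \eqref{eqn-formal} with the series \(M_\nu\), \(\nabla M_\nu\) and \(M_\mu\) truncated at degree \(J\).
By \eqref{eqn-formal}, the polynomial \(H\) has only terms of degree between \(J+1\) and \(2J\).
Thus \(\|H[r]\|_{L^1}\leq Cr^{-J-1}(|A_k|+|V_k|)\) as well.
Step 3 gives \(E[|A_k|+|V_k|]\leq CR^J\), and \(r^{-J-1}R^J\leq\kappa^{-J}\).
\end{proof}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm-main}]
By Jensen's inequality it suffices to treat \(q\geq p\) and \(q=p-1\).
Fix \(\eps>0\), and choose \(J\geq p+1\) with \(J\eps\geq q+2\), so that \(\kappa^{-J}\leq n^{-q-2}\).
By \eqref{eqn-crude} and the Cauchy--Schwarz inequality,
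\begin{equation}
\label{eqn-bad}
P(\Gamma^c)\leq Cn^{-q}\quad\text{implies}\quad E[\Delta_n^q\1_{\Gamma^c}]\leq C.
\end{equation}

\emph{Step 1.} Let \(q\geq p\).
Apply Proposition~\ref{prop-poly} with \(\iota=1\), \(R=D\) and \(r=\kappa D\).
We use a single label and set \(F_k=A_k[r](\cdot-\bar S_k)\).
Then \(\int F_k=1\).
By \eqref{eqn-bump}, \eqref{eqn-small} and \eqref{eqn-residual}, Lemma~\ref{lem-filter} applies with \(e=C\kappa^{-J}\).
On \(\Gamma\) we have \(|U+S_k-\bar S_k|\leq r\) for \(0\leq k\leq n\), and hence \(\Delta_n\leq2r\).
Together with \eqref{eqn-bad}, this gives \(\|\Delta_n\|_q\leq Cn^{\gamma_1+3\eps}\).

\emph{Step 2.} Let \(q=p-1\) and take \(\iota=0\).
The mass \(A_k(0)\) now fluctuates.
We pass this fluctuation on to labels that are successively rarer and allow larger errors.
Let \(L=\lceil q\log_2n\rceil\).
For \(1\leq l\leq L\), let \((A^l_k)\) be given by Proposition~\ref{prop-poly} with \(R_l=2^{l/(p-1)}D\), for which \(\delta=2^{-l}\).
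Put \(r_l=\kappa R_l\), \(c_l=1-2^{-l}\), \(c_0=0\) and \(A^0_k=1\), and define
\[
P^l_k=c_lA^l_k-c_{l-1}A^{l-1}_k,\qquad F_k(l,x)=P^l_k[r_l](x-\bar S_k).
\]
Then \(F_0(l,\cdot)=2^{-l}\varphi_{r_l}\) and \(1-\int F_0=2^{-L}\leq n^{-q}\).

We check the three quantities in \eqref{eqn-errors}.
Since \(c_l-c_{l-1}=2^{-l}\) and \(r_l\) increases with \(l\), the bound \eqref{eqn-small} gives \(\|\,|2^lP^l_k-1|_{r_l}\|_J\leq C/\kappa\).
By \eqref{eqn-bump}, \(E\|F_k^-\|_{L^1}\leq C\kappa^{-J}\).
The total mass telescopes to \(\int F_k=c_LA^L_k(0)\), so
\[
E\Bigl(\int F_k-1\Bigr)^+\leq E\bigl(|A^L_k(0)-1|-2^{-L}\bigr)^+\leq E\bigl|2^L(A^L_k(0)-1)\bigr|^J\leq C\kappa^{-J}.
\]
By linearity and \eqref{eqn-residual}, the third quantity is at most \(CL\kappa^{-J}\).

Lemma~\ref{lem-filter} now gives a causal coupling with \(P(\Gamma^c)\leq Cn^{-q}\), with \(P(\Gamma,\ell=l)\leq2^{-l}\), and with \(\Delta_n\leq2r_\ell\) on \(\Gamma\).
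By \eqref{eqn-bad},
\[
E[\Delta_n^q]\leq C+\sum_{l=1}^L2^{-l}(2r_l)^{p-1}=C+L\,(2n^{\gamma_0+3\eps})^{q}.
\]
As \(\eps\) is arbitrary, Steps 1 and 2 prove the upper bound in (i).

\emph{Step 3.} For each \(i\geq0\), take a causal coupling of \(2^i\) steps whose mean error \(E[\Delta^{(i)}]\) is within \(1\) of the infimum.
Concatenating these couplings independently gives a causal coupling of the infinite walks.
Fix \(\eps>0\).
By the case \(q=1\), Markov's inequality and the Borel--Cantelli lemma, almost surely \(\Delta^{(i)}\leq2^{i(\gamma_0+\eps)}\) for all large \(i\).
Summing over the blocks gives \(\Delta_n=O(n^{\gamma_0+\eps})\) almost surely.
\end{proof}

\section{Optimality of the exponents}
\label{sec-lower}

We now show that every causal coupling is subject to the same cascade.

\begin{prop}
\label{prop-lower}
Let Assumption~\ref{asmp} hold and fix \(a\in(0,1/5)\).
There is \(C\) such that, for every \(n\), every causal coupling, and every \(D\in[n^a,n^{1/5}]\):
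\begin{enumerate}[(i)]
\item \(P(\Delta_n\leq D)\leq C\,(D^{1/\gamma_0}/n)^{2^{-p-1}}\);
\item if \(\|\Delta_n\|_p\leq D\), then \(1\leq C\,(D^{1/\gamma_1}/n)^{2^{-p}}\).
\end{enumerate}
\end{prop}

\begin{proof}
Write \(Z_k=S_k-\bar S_k\) and \(N=n/D^2\geq1\).
We treat the two cases together, using a killing time \(\rho\) and a \((\G_k)\)-stopping time \(\tau\).
In case (i), let
\[
\iota=0,\qquad\rho=\inf\{k:|Z_k|>D\},\qquad\tau=n.
\]
In case (ii), let
\[
\iota=1,\qquad\rho=\infty,\qquad\tau=n\wedge\inf\{k:E[\Delta_n^p|\G_k]>2D^p\};
\]
here Doob's inequality gives \(P(\tau=n)\geq1/2\).
For \(|\beta|\leq p+1\), define the conditional moments, their drifts and their martingale increments by
\begin{gather*}
u_\beta(k)=E[\1_{\{k<\rho\}}(Z_k/D)^\beta|\G_k],\qquad \bar u_\beta(k)=E[u_\beta(k+1)|\G_k],\\
e_\beta(k)=\bar u_\beta(k)-u_\beta(k),\qquad x_\beta(k)=u_\beta(k+1)-\bar u_\beta(k).
\end{gather*}
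In both cases, for \(|\beta|\leq p\),
\begin{equation}
\label{eqn-ubound}
|\bar u_\beta(k)|\leq2\ \text{ on }\{k<\tau\},\qquad E|u_\beta(\tau)|\leq1.
\end{equation}
For \(0\leq j\leq p\) and \(|\beta|\leq p\), set
\[
\mathcal D_j=1+\sum_{|\beta'|\leq j}E\sum_{k<\tau}|e_{\beta'}(k)|,\qquad \mathcal E_\beta=E\sum_{k<\tau}\min\{x_\beta(k)^2,|x_\beta(k)|\}.
\]

\emph{Step 1.} We derive the moment equations.
Since \(Z_k+\xi_{k+1}=Z_{k+1}+\eta_{k+1}\),
\[
E\Bigl[\1_{\{k<\rho\}}\Bigl(\frac{Z_k+\xi_{k+1}}{D}\Bigr)^\beta\Big|\G_k\Bigr]
=E\Bigl[\1_{\{k+1<\rho\}}\Bigl(\frac{Z_{k+1}+\eta_{k+1}}{D}\Bigr)^\beta\Big|\G_k\Bigr]+r_\beta(k),
\]
where \(r_\beta(k)=E[\1_{\{\rho=k+1\}}((Z_k+\xi_{k+1})/D)^\beta|\G_k]\).
By causality, \(\xi_{k+1}\) is independent of the joint past, so the left-hand side equals
\[
\sum_{\alpha\leq\beta}\binom\beta\alpha D^{-|\alpha|}\mu_\alpha u_{\beta-\alpha}(k).
\]
Conditioning first on \(\G_{k+1}\), the expectation on the right equals
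\[
\sum_{\alpha\leq\beta}\binom\beta\alpha D^{-|\alpha|}E[\eta_{k+1}^\alpha u_{\beta-\alpha}(k+1)|\G_k].
\]
We insert \(u(k+1)=u(k)+e(k)+x(k)\), and use that \(\eta_{k+1}\) is independent of \(\G_k\).
The moments of order at most \(p\) cancel, and we are left with
\begin{equation}
\label{eqn-moment}
D^{-|\beta|}(\mu_\beta-\nu_\beta)\,u_0(k)=e_\beta(k)+R_\beta(k)\qquad(|\beta|\leq p+1),
\end{equation}
where
\[
R_\beta(k)=r_\beta(k)+\sum_{0\neq\alpha\leq\beta}\binom\beta\alpha\Bigl(D^{-|\alpha|}\nu_\alpha e_{\beta-\alpha}(k)+E[(\eta_{k+1}/D)^\alpha x_{\beta-\alpha}(k)|\G_k]\Bigr).
\]

\emph{Step 2.} We bound the fluctuation of a moment by its drift:
\begin{equation}
\label{eqn-energy}
\mathcal E_\beta\leq6\,\mathcal D_{|\beta|}\qquad(|\beta|\leq p).
\end{equation}
Let \(\Phi(u)=u^2\) for \(|u|\leq3\), and \(\Phi(u)=6|u|-9\) otherwise.
This function is convex and \(6\)-Lipschitz.
For \(|u|\leq2\) and \(x\in\R\),
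\[
\Phi(u+x)-\Phi(u)-\Phi'(u)x\geq\min\{x^2,|x|\}.
\]
Indeed, equality holds for \(|x|\leq1\), and the case \(|x|>1\) follows by convexity.
On \(\{k<\tau\}\), \eqref{eqn-ubound} therefore gives
\[
\Phi(u_\beta(k+1))-\Phi(u_\beta(k))\geq\Phi'(\bar u_\beta(k))x_\beta(k)+\min\{x_\beta(k)^2,|x_\beta(k)|\}-6|e_\beta(k)|.
\]
Sum over \(k<\tau\) and take expectations.
The first term on the right has conditional mean zero, while \(\Phi\geq0\) and \(E\Phi(u_\beta(\tau))\leq6\).
This proves \eqref{eqn-energy}.

\emph{Step 3.} We bound \(R_\beta\) in terms of the lower moments:
\begin{equation}
\label{eqn-rest}
E\sum_{k<\tau}|R_\beta(k)|\leq C\Bigl(\mathcal D_{j-1}+\sqrt{N\mathcal D_{j-1}}\Bigr)\qquad(|\beta|\leq j,\ 1\leq j\leq p+1).
\end{equation}
Killing happens at most once, and \(D\geq n^a\).
Hence \eqref{eqn-crude} gives
\[
E\sum_{k<n}|r_\beta(k)|\leq E\Bigl(1+\max_{k\leq n}|\xi_k|/D\Bigr)^{p+1}\leq C.
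\]
The terms containing \(e_{\beta-\alpha}\) contribute at most \(C\mathcal D_{j-1}\).
For the others, write \(\eta=\eta_{k+1}\) and \(x=x_{\beta-\alpha}(k)\).
Since \(1\leq|\alpha|\leq p+1\),
\[
|(\eta/D)^\alpha x|\leq\frac{|\eta|}{D}|x|\1_{\{|x|\leq1\}}+|x|\1_{\{|x|>1\}}+|\eta|^{p+1}\1_{\{|\eta|>D\}}|x|.
\]
We sum over \(k<\tau\) and take expectations.
The first term contributes at most \(C\sqrt{N\mathcal E_{\beta-\alpha}}\), by the Cauchy--Schwarz inequality.
The second contributes at most \(\mathcal E_{\beta-\alpha}\).
The third contributes at most \(C\), because \(\|x\|_2\leq Cn^{p/2}\) by \eqref{eqn-crude}, while \(\||\eta|^{p+1}\1_{\{|\eta|>n^a\}}\|_2\) decays faster than any power of \(n\).
Now \eqref{eqn-rest} follows from \eqref{eqn-energy}.

\emph{Step 4.} We iterate.
For \(|\beta|\leq p\), equation \eqref{eqn-moment} reads \(e_\beta=-R_\beta\).
Thus
\[
\mathcal D_j\leq C\bigl(\mathcal D_{j-1}+\sqrt{N\mathcal D_{j-1}}\bigr)\qquad(1\leq j\leq p).
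\]
In case (i), \(e_0=-r_0\) gives \(\mathcal D_0\leq2\).
In case (ii), we have \(u_0=1\) and \(r_\beta=0\), so \(R_\beta=0\) for \(|\beta|\leq1\) and \(\mathcal D_1=1\).
By induction, \(\mathcal D_j\leq CN^{1-2^{\iota-j}}\) for \(\iota\leq j\leq p\).

Now take \(\beta\) as in Assumption~\ref{asmp}(ii).
We sum \eqref{eqn-moment} over \(k<\tau\) and take expectations.
Since \(E\sum_{k<\tau}e_\beta(k)=E[u_\beta(\tau)]\), the bound \eqref{eqn-rest} gives
\begin{equation}
\label{eqn-final}
D^{-p-1}\,E\sum_{k<\tau}u_0(k)\leq C\,E|u_\beta(\tau)|+CN^{1-2^{\iota-p-1}}.
\end{equation}
In case (i), \(|u_\beta(\tau)|\leq1\).
In case (ii), we use \eqref{eqn-crude} and \(D\leq n^{1/5}\) to get
\[
E|u_\beta(\tau)|\leq E[(\Delta_n/D)^{p+1}]\leq\frac{n^{3/5}}{D}+E[\Delta_n^{p+1}\1_{\{\Delta_n>n^{3/5}\}}]\leq CN^{3/4}\leq CN^{1-2^{-p}}.
\]
So the first term on the right of \eqref{eqn-final} can be absorbed into the second.
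Finally, \(E\sum_{k<\tau}u_0(k)\) is at least \(nP(\Delta_n\leq D)\) in case (i), and at least \(n/2\) in case (ii).
Multiplying \eqref{eqn-final} by \(D^{p+1}/n=D^{p-1}/N\) proves both claims, since
\[
D^{p-1}N^{-2^{\iota-p-1}}=(D^{1/\gamma_\iota}/n)^{2^{\iota-p-1}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm-main}]
Take \(a=\gamma_0/2\), and note that \(\gamma_0<\gamma_1\leq1/6\).
For small \(c>0\) and large \(n\), Proposition~\ref{prop-lower} gives \(P(\Delta_n>cn^{\gamma_0})\geq1/2\) and \(\|\Delta_n\|_p>cn^{\gamma_1}\).
This proves the lower bound in (i).
For \(0<\eps<\gamma_0/2\), it also shows that \(P(\Delta_n\leq n^{\gamma_0-\eps})\) is summable along \(n=2^i\).
The Borel--Cantelli lemma and the monotonicity of \(\Delta_n\) give the lower bound in (ii).
\end{proof}

\section{Rates of discrete approximation}
\label{sec-disc}

Let \(B\) be a standard Brownian motion in \(\R^d\), and let
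\[
W^n_t=n^{-1/2}\bigl(S_{\lfloor nt\rfloor}+(nt-\lfloor nt\rfloor)\xi_{\lfloor nt\rfloor+1}\bigr),\qquad t\in[0,1].
\]

\begin{thm}[Donsker's theorem in causal distance]
\label{thm-donsker}
Let Assumption~\ref{asmp} hold with \(\nu\) the standard Gaussian law, and let \(q\geq1\) and \(\gamma\) be as in Theorem~\ref{thm-main}(i).
There is \(c>0\) such that, for every \(\eps>0\) and all sufficiently large \(n\), both \(\CW_q(W^n,B)\) and \(\CW_q(B,W^n)\) lie between \(cn^{\gamma-1/2}\) and \(n^{\gamma-1/2+\eps}\).
\end{thm}

\begin{proof}
Assumption~\ref{asmp} is symmetric in \(\mu\) and \(\nu\), so Theorem~\ref{thm-main} applies in both directions.
For either source, the increments after time \(k/n\) are independent of its own past.
Under a causal coupling they are therefore independent of the joint past.
So the grid increments, multiplied by \(\sqrt n\), satisfy \eqref{eqn-causal}, and the lower bound follows.

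For the upper bound, denote the rescaled grid increments of the source by \(\xi_k\).
Generate steps \(\eta_k\) with the step law of the target as in Theorem~\ref{thm-main}, using auxiliary randomness independent of the source.
Draw one more independent step \(\eta_0\), and build the target from \(\eta_0,\dots,\eta_{n-1}\).
If the target is Brownian, fill in the grid intervals with independent Brownian bridges.
The target on \([0,(k+1)/n]\) depends only on \(\xi_1,\dots,\xi_k\) and on auxiliary randomness, so the coupling is causal.
Moreover, \(\sqrt n\,\|W^n-B\|_\infty\) is at most \(\Delta_n+2\max_{0\leq k\leq n}|\eta_k|\) plus the largest supremum of \(n\) standard Brownian bridges.
The last two terms are \(O(n^\eps)\) in \(L^q\) for every \(\eps>0\).
\end{proof}

Now let \(d=1\), and consider a scalar Stratonovich equation and its Wong--Zakai scheme,
\begin{equation}
\label{eqn-sde}
\md X_t=b(X_t)\md t+\sigma(X_t)\circ\md B_t,\qquad \md X^n_t=b(X^n_t)\md t+\sigma(X^n_t)\md W^n_t,\qquad X_0=X^n_0=x_0,
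\end{equation}
where \(b\in C^1_b\), \(\sigma\in C^2_b\) and \(\inf\sigma>0\).

\begin{cor}
\label{cor-sde}
Theorem~\ref{thm-donsker} remains true with \((X^n,X)\) in place of \((W^n,B)\).
Moreover, let \((Y^n,Y)\) be a second pair of the form \eqref{eqn-sde}.
Suppose that the steps of both schemes have finite moments of all orders, which are Gaussian up to order \(p\).
Then, for every Lipschitz cost \(c\) and every \(\eps>0\),
\begin{equation}
\label{eqn-value}
|\Tc(X^n,Y^n;c)-\Tc(X,Y;c)|\leq Cn^{\gamma_0-1/2+\eps}.
\end{equation}
\end{cor}

\begin{proof}
With \(h(x)=\int_0^x\md u/\sigma(u)\), the solution \(x\) driven by a path \(z\) satisfies
\[
h(x_t)=h(x_0)+\int_0^t(b/\sigma)(x_s)\md s+z_t.
\]
The function \(h\) is bi-Lipschitz and \(b/\sigma\) is Lipschitz.
By Gronwall's lemma, the map \(z\mapsto x\) is bi-Lipschitz for the uniform norm.
Both this map and its inverse are non-anticipative, so it preserves natural filtrations.
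This gives the first claim.
By Lemma~\ref{lem-glue},
\[
\Tc(X^n,Y^n;c)\leq\Tc(X,Y;c)+C\bigl(\CW_1(X^n,X)+\CW_1(Y,Y^n)\bigr),
\]
and likewise with the two problems exchanged.
The upper bounds for \(q=1\) give \eqref{eqn-value}.
\end{proof}

\begin{rmk}
The exponent in \eqref{eqn-value} cannot be improved in this generality.
Take the same equation twice and \(c(x,y)=\|x-y\|_\infty\wedge1\).
Use Gaussian steps for \(Y^n\), and steps whose moment of order \(p+1\) is not Gaussian for \(X^n\).
Then \(\Tc(X,Y;c)=0\), while Proposition~\ref{prop-lower}(i) bounds \(\Tc(X^n,Y^n;c)\) from below by a multiple of \(n^{\gamma_0-1/2}\).
\end{rmk}

\section{Stability without time shifts}
\label{sec-stab}

We write \((X^n,\bF^n)\to(X,\bF)\) if there are \(\eps_n\downarrow0\) and couplings in \(\Pi_{\eps_n}(\bF^n,\bF)\), with transposes in \(\Pi_{\eps_n}(\bF,\bF^n)\), under which the distance between \(X^n\) and \(X\) tends to zero in probability.
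This is convergence in the relaxed adapted Wasserstein distance of \citet{bbpsz} for a bounded metric, which we call adapted weak convergence.
It is implied by convergence along vanishing time shifts \citep[Section 4]{jl}.

\begin{defn}
A filtration \(\bF\) is \emph{delayable} if there are \(a_m>0\) and \(\chi_m\in\Pi_{-a_m}(\bF,\bF)\) with the following property.
For every random variable \(\psi\) with values in a Polish space, the distance between \(\psi(\omega)\) and \(\psi(\omega')\) tends to zero in probability under \(\chi_m(\md\omega,\md\omega')\).
\end{defn}

The marginals of \(\chi_m\) are fixed, so it suffices to check this for a class of real random variables that is dense in \(L^1\).

\begin{thm}[Stability]
\label{thm-stab}
Assume the following:
\begin{enumerate}[(i)]
\item \((X^n,\bF^n)\to(X,\bF)\) and \((Y^n,\bG^n)\to(Y,\bG)\);
\item the completion of \(\bF\) is right-continuous, and at least one of \(\bF\), \(\bG\) is delayable;
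\item \(c_n\) and \(c\) are continuous and non-negative, and \(c_n\to c\) uniformly on compact sets;
\item \(c_n(x,y)\leq f_n(x)+g_n(y)\), where \((f_n(X^n))\) and \((g_n(Y^n))\) are uniformly integrable.
\end{enumerate}
Then \(\Tc(X^n,Y^n;c_n)\to\Tc(X,Y;c)\).
\end{thm}

\begin{proof}
Suppose that the law of \((X^n,Y^n)\) under \(\pi_n\) converges weakly to the law of \((X,Y)\) under \(\pi\).
Then \(E_{\pi_n}[c_n(X^n,Y^n)]\to E_\pi[c(X,Y)]\), by (iii), (iv) and Skorokhod's representation theorem.
We use this fact twice, with one sequence \((\eps_n)\) for both convergences in (i).

\emph{Step 1.} Let \(\pi_n\) be causal and optimal up to \(1/n\), and pass to a subsequence realizing the limit inferior of the values.
Gluing \(\pi_n\) with the couplings from (i) gives \(\pi_n'\in\Pi_{2\eps_n}(\bF,\bG)\).
Choose Polish topologies on the underlying spaces for which \(X\) and \(Y\) are continuous.
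Along a further subsequence, \(\pi_n'\) converges weakly to a coupling \(\pi\).
As the marginals are fixed, expectations of products \(\phi(\omega)\psi(\omega')\) of bounded measurable functions converge as well.

Let \(s>t\), let \(\phi\) be bounded and \(\F_1\)-measurable, and let \(\psi\) be bounded and \(\G_t\)-measurable.
Then \(E_{\pi_n'}[(\phi-E[\phi|\F_s])\psi]=0\) for large \(n\).
Letting \(n\to\infty\) and then \(s\downarrow t\) shows that \(\pi\) is causal.
The law of \((X^n,Y^n)\) under \(\pi_n\) converges to that of \((X,Y)\) under \(\pi\).
Hence \(\liminf_n\Tc(X^n,Y^n;c_n)\geq\Tc(X,Y;c)\).

\emph{Step 2.} Let \(\pi\in\Pi_{\mathfrak c}(\bF,\bG)\), and suppose that \(\bF\) is delayable.
Choose \(m(n)\to\infty\) so slowly that \(a_{m(n)}\geq2\eps_n\) for large \(n\).
We glue along the chain
\[
\bF^n\longrightarrow\bF\xrightarrow{\ \chi_{m(n)}\ }\bF\xrightarrow{\ \pi\ }\bG\longrightarrow\bG^n.
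\]
The total lag is \(2\eps_n-a_{m(n)}\leq0\), so the outer coupling is causal by Lemma~\ref{lem-glue}.
Under it, the law of \((X^n,Y^n)\) converges to that of \((X,Y)\) under \(\pi\).
Hence \(\limsup_n\Tc(X^n,Y^n;c_n)\leq E_\pi[c(X,Y)]\).
If \(\bG\) is delayable, we insert the delay after \(\pi\) instead.
\end{proof}

Recall that a subfiltration is \emph{immersed} if its martingales remain martingales in the larger filtration.

\begin{prop}
Every filtration immersed in the filtration of a L\'evy process is delayable.
\end{prop}
\begin{proof}
Let \(L\) be the L\'evy process and \(L''\) an independent copy.
For \(a>0\), the process \(L'_t=L''_{t\wedge a}+L_{(t-a)^+}\) has the same law as \(L\), and the law of \((L,L')\) belongs to \(\Pi_{-a}(\bF^L,\bF^L)\).
As \(a\to0\), we have \(L'_t-L_t\to0\) in probability for every \(t\).
Bounded continuous cylinder functions are dense in \(L^1\), so \(\bF^L\) is delayable.
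If \(\bF\) is immersed in \(\bF^L\), then \(E[\,\cdot\,|\F_1]\) maps \(\F^L_s\)-measurable variables to \(\F_s\)-measurable ones.
The same couplings therefore restrict to elements of \(\Pi_{-a}(\bF,\bF)\).
\end{proof}

This covers the scalar fractional equations of \citet[Section 5]{jl}, whose filtrations are Brownian.
The other marginal in Theorem~\ref{thm-stab} need not have any such structure.
Our last result shows that delayability is the right condition, and that it is not automatic.

\begin{thm}
\label{thm-counter}
\leavevmode
\begin{enumerate}[(i)]
\item Let \(X\) be a continuous process with constant initial value whose natural filtration is not delayable.
Let \(X^n_t=X_{(t-1/n)^+}\) and \(c(x,y)=\|x-y\|_\infty\wedge1\).
Then \(X^n\to X\), but
\[
\liminf_{n\to\infty}\Tc(X^n,X;c)>0=\Tc(X,X;c).
\]
\item There is a martingale \(X=\int_0^\cdot\sigma_t\md W_t\), with \(W\) a Brownian motion and \(1\leq\sigma\leq2\), whose natural filtration is right-continuous after completion and is not delayable.
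\end{enumerate}
\end{thm}

\begin{proof}
For (i), note that \(\F^n_t=\F_{t-1/n}\) for \(t\leq1\).
The identity coupling shows that \(X^n\to X\), and it belongs to \(\Pi_{-1/n}(\bF,\bF^n)\).
Suppose that \(\Tc(X^n,X;c)\to0\) along a subsequence.
Gluing then gives couplings in \(\Pi_{-1/n}(\bF,\bF)\) under which the distance between the two copies of \(X\) tends to zero in probability.
Since \(X\) generates \(\F_1\), the filtration would be delayable.

For (ii), let \(n_k=4^k\), \(m_k=n_k^2\) and \(I_k=(2^{-k},2^{1-k}]\) for \(k\geq1\).
Cut \(I_k\) into two halves, and each half into \(m_{k+1}\) slots of equal length.
Let \(B\) be a Brownian motion.
From its increment over the first slot of each half, extract a uniform symbol in \(\{1,\dots,n_k\}\).
Encode the two symbols as one number \(\zeta_k\in\{1,\dots,m_k\}\).
Note that \(\zeta_{k+1}\) is known when \(I_k\) begins.

We obtain \(W\) from \(B\) by exchanging the increment paths on two slots in each half of \(I_k\).
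In the first half we exchange slot \(1\) and slot \(\zeta_{k+1}\).
In the second half we exchange slot \(1\) and slot \(m_{k+1}+1-\zeta_{k+1}\).
Then \(W\) agrees with \(B\) at the times \(2^{-k}\), and given \(\F^B_{2^{-k}}\) its later increments are Brownian.
Thus \(W\) is a Brownian motion, and \(\zeta_k\) is read from \(W\) on the two slots selected by \(\zeta_{k+1}\).

Set \(\sigma=1+\zeta_{k+1}/m_{k+1}\) on \(I_k\).
The quadratic variation of \(X\) reveals \(\sigma\), so up to null sets
\[
\F_t=\F^B_{2^{-k}}\vee\sigma\bigl(W_s-W_{2^{-k}}:2^{-k}\leq s\leq t\bigr)\quad(t\in I_k),\qquad \F_{2^{-k}}=\F^B_{2^{-k}}.
\]
Hence \(W\) is an \(\bF\)-Brownian motion, and the completion of \(\bF\) is right-continuous.

Let \(a>0\) and \(\chi\in\Pi_{-a}(\bF,\bF)\), and mark the target with primes.
Fix \(i\neq i'\), and consider the event \(\{\zeta_{k+1}=i,\ \zeta'_{k+1}=i'\}\).
In one of the two halves of \(I_k\), the slot selected by \(i'\) ends no later than the time \(s\) at which the slot selected by \(i\) begins.
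The event, and the symbol read by the target on its slot, are measurable for \(\F_s\vee\F'_s\).
The symbol read by the source is a function of the increments of \(W\) after \(s\).
By causality, it is independent of \(\F_s\vee\F'_s\).
Summing over \(i\neq i'\), we obtain
\[
\chi(\zeta_k=\zeta_k')\leq\chi(\zeta_{k+1}=\zeta'_{k+1})+1/n_k.
\]
If \(2^{1-k}<a\), then \(\zeta_k'\) is independent of the source, so \(\chi(\zeta_k=\zeta'_k)=1/m_k\), which tends to zero.
Therefore \(\chi(\zeta_1=\zeta_1')\leq\sum_{k\geq1}4^{-k}=1/3\) for every \(a>0\) and every such \(\chi\).
This shows that \(\bF\) is not delayable.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Acciaio et~al.(2020)]{abz}
B.~Acciaio, J.~Backhoff-Veraguas, and A.~Zalashko.
Causal optimal transport and its links to enlargement of filtrations and continuous-time stochastic optimization.
\emph{Stochastic Process. Appl.}, 130:2918--2953, 2020.

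\bibitem[Backhoff et~al.(2017)]{bblz}
J.~Backhoff, M.~Beiglb\"ock, Y.~Lin, and A.~Zalashko.
Causal transport in discrete time and applications.
\emph{SIAM J. Optim.}, 27:2528--2562, 2017.

\bibitem[Backhoff et~al.(2026)]{bbez}
J.~Backhoff, E.~Bayraktar, I.~Ekren, and A.~Zitridis.
Analytical approach to continuous-time causal optimal transport.
arXiv:2605.19978, 2026.

\bibitem[Bartl et~al.(2025)]{bbpsz}
D.~Bartl, M.~Beiglb\"ock, G.~Pammer, S.~Schrott, and X.~Zhang.
The Wasserstein space of stochastic processes in continuous time.
arXiv:2501.14135, 2025.

\bibitem[Burkholder(1973)]{burkholder}
D.~L. Burkholder.
Distribution function inequalities for martingales.
\emph{Ann. Probab.}, 1:19--42, 1973.

\bibitem[Eckstein and Pammer(2024)]{ep}
S.~Eckstein and G.~Pammer.
Computational methods for adapted optimal transport.
\emph{Ann. Appl. Probab.}, 34:675--713, 2024.

\bibitem[\'Emery and Schachermayer(1999)]{es}
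M.~\'Emery and W.~Schachermayer.
Brownian filtrations are not stable under equivalent time-changes.
In \emph{S\'eminaire de Probabilit\'es XXXIII}, Lecture Notes in Math. 1709, pages 267--276. Springer, 1999.

\bibitem[He and Yuan(2026)]{hy}
X.~He and F.~Yuan.
Approximating It\^o processes in adapted Wasserstein distance with finite support laws.
arXiv:2611.22282, 2026.

\bibitem[Jiang and Lim(2026)]{jl}
Y.~Jiang and F.~R. Lim.
Stability, discretization, and optimality of continuous-time causal optimal transport.
arXiv:2611.00353, 2026.

\bibitem[Kiefer(1969)]{kiefer}
J.~Kiefer.
On the deviations in the Skorokhod--Strassen approximation scheme.
\emph{Z. Wahrsch. Verw. Gebiete}, 13:321--332, 1969.

\bibitem[Koml\'os et~al.(1975)]{kmt}
J.~Koml\'os, P.~Major, and G.~Tusn\'ady.
An approximation of partial sums of independent RV's, and the sample DF. I, II.
\emph{Z. Wahrsch. Verw. Gebiete}, 32:111--131, 1975, and 34:33--58, 1976.

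\bibitem[Lassalle(2018)]{lassalle}
R.~Lassalle.
Causal transport plans and their Monge--Kantorovich problems.
\emph{Stoch. Anal. Appl.}, 36:452--484, 2018.

\bibitem[Zaitsev(1998)]{zaitsev}
A.~Yu. Zaitsev.
Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments.
\emph{ESAIM Probab. Stat.}, 2:41--108, 1998.

\end{thebibliography}

\end{document}
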